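\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\def\A{\mathcal A}
\def\D{\mathcal D}
\def\J{\mathcal J}
\def\L{\mathcal L}
\def\O{\mathcal O}
\def\m{\mathfrak m}
\def\QQ{\mathbb Q}
\def\ZZ{\mathbb Z}
\def\CC{\mathbb C}
\def\p{\partial}
\def\a{\alpha}
\def\b{\beta}
\def\z{\zeta}
\def\lan{\langle}
\def\ran{\rangle}
\def\Res{\operatorname{Res}}
\def\ev{\operatorname{ev}}
\def\Td{\operatorname{Td}}
\def\ch{\operatorname{ch}}
\def\tr{\operatorname{tr}}

\title[Quantum Riemann--Roch in Morava Theories]{The Quantum Riemann--Roch Theorem in Morava Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov--Witten invariants with values in Morava $E$-theory are sensitive to the automorphisms of stable maps. We show that for every projective manifold they are nevertheless determined by the rational invariants. This holds at every height, in all genera at odd primes, and for pointed genus-0 curves at all primes. The same follows for Morava $K$-theory at an odd prime $p$ when the target has no $p$-torsion in cohomology. In genus 0 we give the relation explicitly, by characterizing the values of the J-function through their expansions at the torsion points of the formal group. This extends the theorem of Givental and Tonita from K-theory to all heights and all complex orientations. As applications we obtain a substitute for the divisor equation, a reconstruction formula, and a descendant multiple cover formula for Calabi--Yau threefolds.
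\end{abstract}

\maketitle

\section{Formulations}

Let $X$ be a complex projective manifold, and $X_{g,n,d}$ the moduli stack of stable maps to it of genus $g$ and degree $d\in H_2(X,\ZZ)/\text{torsion}$ with $n$ marked points. Let $E$ be Morava $E$-theory of height $h$ at a prime $p$, regarded as $\ZZ/2$-graded. Fix a complex orientation $x\in E^0(\CC P^\infty)$, with formal group law $F$. An element of $E^*(X)[[x]]$ gives a class on $X_{g,n,d}$ for each marked point: pull back the coefficients by $\ev_i$, and replace $x$ with the Euler class of the cotangent line $L_i$. The {\em descendant invariants}
\[ \lan a_1,\dots,a_n\ran^E_{g,n,d}\in E_0,\qquad a_i\in E^*(X)[[x]], \]
are the virtual integrals of products of such classes. We use the integration over global Kuranishi charts introduced by Abouzaid, McLean and Smith \cite{AMS}, and apply it to the chart defined by the algebraic obstruction theory (Section 2, Step 1).

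The problem we solve is to express these invariants through the rational ones. Put $\Lambda=\ZZ_p^h$, and let $\Lambda^*$ be the group of its complex characters, written additively. Let $R$ be the character ring of Hopkins, Kuhn and Ravenel \cite{HKR}. It is a $\QQ$-algebra containing $E_0$, over which the torsion points $x_\chi$ of $F$ are labeled by $\chi\in\Lambda^*$. Put $H=H^*(X,R)$, and write $\ch:E^*(X)\to H$ for the Chern--Dold character.

\medskip

{\bf Theorem 1.} {\em Suppose that $p$ is odd, or that $g=0$ and $n>0$. Let $\a_i\in E^*(X)$ and $\varphi_i\in E_0[[x]]$. Then $\lan \a_1\varphi_1,\dots,\a_n\varphi_n\ran^E_{g,n,d}$ is a polynomial in the rational descendant invariants of $X$ of genus $\leq g$. Their insertions are products of components of $\ch\a_i$, of $\ch T_X$, and of the diagonal class. The coefficients of the polynomial lie in $R$, and depend on $X$ only through $\dim X$, the semigroup of effective degrees, and the values of $c_1(X)$ on it.}

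\medskip

The explicit answer in genus 0 is a recursion over the open subgroups of $\Lambda$. To state it, we enlarge the class of theories.

An {\em Euler system} $\theta$ on $\Lambda$ is a collection of series $\theta_\chi(y)\in R[[y]]$, $\chi\in\Lambda^*$, such that
\[ c_0(y):=y/\theta_0(y)\quad\text{and}\quad c_\chi(y):=1/\theta_\chi(y),\ \ \chi\neq0, \]
are invertible power series. The {\em Morava system} is $\theta_\chi(y)=F(x_\chi,\exp_F y)$. An Euler system {\em induces} one on each open subgroup $\Gamma\subset\Lambda$:
\[ \theta^\Gamma_\eta(y):=\prod_{\chi|_\Gamma=\eta}\theta_\chi(y). \]
Put $s_\chi=\log(c_\chi/c_\chi(0))$ and $\kappa(\theta)=c_0(0)$. For the Morava system, $\kappa=1$. For a virtual bundle $V=\bigoplus V_\chi$ with a fiberwise action of $\Lambda$, put
\[ \Td_\theta(V):=\prod_\chi\ \prod_{\text{Chern roots $y$ of $V_\chi$}}c_\chi(y). \]

Let $IX_{g,n,d}$ denote the {\em iterated inertia stack}. It parameterizes stable maps with an action of $\Lambda$ by automorphisms. On it, $L_i$ has a character $\chi_i$ and a Chern class $\psi_i$. We will check that for the Morava system
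\begin{equation}\label{char}
\lan a_1,\dots,a_n\ran^E_{g,n,d}=\int_{[IX_{g,n,d}]^{vir}}\Td_\theta(T^{vir})\prod_i a_i^{\chi_i}(\psi_i).
\end{equation}
Here $a^\chi(z)\in H[[z]]$ is obtained from $a$ by applying $\ch$ and setting $x=\theta_\chi(z)$. Pull-backs by evaluation maps are omitted from the notation.

Our ground ring consists of formal series over $R$ in Novikov's monomials $Q^d$ and in auxiliary parameters, even or odd. Elements of the ideal $\m$ generated by these variables are called {\em small}. All finiteness conditions are understood modulo each power of $\m$.

The {\em adelic space} $\A$ consists of collections $f=(f^\z)_{\z\in\Lambda^*}$ of Laurent series $f^\z\in H((z))$, of which only finitely many have a pole. Let $\A_+$ consist of the collections without poles. Let $\A_-$ be spanned over $H$ by the Taylor coefficients in $\psi$ of the collections $\bigl(1/\theta_{-\z-\chi}(-z-\psi)\bigr)_\z$, where $\chi\in\Lambda^*$. The coefficient of $\psi^k$ has one pole, at $\z=-\chi$, of order $k+1$ and with invertible leading term. Hence $\A=\A_+\oplus\A_-$.

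The {\em dilaton shift} is the collection $\delta^\z=\theta_{-\z}(-z)$. For small $t\in\A_+$, define the {\em J-function} $\J_\theta(t)\in\delta+t+\A_-$ by
\begin{multline}\label{J}
\J^\z_\theta(t)=\theta_{-\z}(-z)+t^\z(z)\\
+\sum_{n,d}\frac{Q^d}{n!\,\Td_\theta(T_X)}\,\ev_{0*}\left([IX_{0,1+n,d}]^{vir}\,\frac{\Td_\theta(T^{vir})\prod_{i=1}^nt^{\chi_i}(\psi_i)}{\theta_{-\z-\chi_0}(-z-\psi_0)}\right).
\end{multline}
Denote its range by $\L_\theta$. For the Morava system it encodes all pointed genus-0 invariants, since by (\ref{char})
\begin{equation}\label{res}
\sum_{n,d}\frac{Q^d}{n!}\lan a,t,\dots,t\ran^E_{0,1+n,d}=-\sum_\z\Res_{z=0}\int_X\Td_\theta(T_X)\,a^{-\z}(-z)\,\J_\theta^\z(t)\,dz.
\end{equation}

The trivial group with $\theta_0(y)=y$ gives the J-function $\J^H$ of rational Gromov--Witten theory. For $\tau\in H$, let $T_\tau\subset H((z))$ be the module over power series in $z$ spanned by the first derivatives of $\tau\mapsto\J^H(\tau)$. The $T_\tau$ are the tangent spaces to Givental's cone, which is swept by the spaces $zT_\tau$ \cite{GiF}. We allow any $\tau$ which is small modulo $H^{\geq4}$. The series converge for dimensional reasons.

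Let $\z\in\Lambda^*$ have order $m$ and kernel $\Gamma$. Define $\Delta_\z\in H((z))$ by
\[ \log\Delta_\z=\sum_{\text{Chern roots $y$ of $T_X$}}\ \sum_{j=1}^m\frac{e^{-jz\p_y}}{1-e^{-mz\p_y}}\,s_{-j\z}(y),\qquad \p_y^{-1}=\int_0^y. \]
This is the Euler--Maclaurin expansion of $\sum_y\sum_{r>0}s_{-r\z}(y-rz)$. Let $\Psi_\z$ be the substitution
\[ z\mapsto mz,\qquad Q^d\mapsto\kappa(\theta^\Gamma)^{c_1(d)}\,Q^{md}. \]
By $\Psi_\z T_\tau$ we mean the module spanned by the image of $T_\tau$ under it.

\medskip

{\bf Theorem 2.} {\em Let $p$ be any prime and $\theta$ any Euler system. A collection $f\in\A$ congruent to $\delta$ modulo $\m$ lies in $\L_\theta$ if and only if

(i) $f^0\in z\Delta_0\Psi_0T_\tau$ for some $\tau$, and

(ii) $f^\z\in\Delta_\z\Psi_\z T_{\tau(\Gamma)}$ for each $\z\neq0$.

\noindent Here $\Gamma=\ker\z$, and $\tau(\Gamma)$ is the unique $\tau$ with which the point $\J_{\theta^\Gamma}(0)$ satisfies condition (i) for the induced system.}

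\medskip

Since $m\geq2$ in (ii), the terms of $\J_\theta$ up to a given degree involve those of $\J_{\theta^\Gamma}(0)$ up to half that degree at most. Thus Theorem 2 computes each invariant from $\J^H$ in finitely many steps.

Return to the Morava system. Let $P_1,\dots,P_r$ be line bundles on $X$. Put $\ell_i=c_1(P_i)$ and $d_i=\ell_i(d)$, and let $e(P_i)\in E^0(X)$ be the Euler classes. For $\Phi\in E_0[[x_1,\dots,x_r]]$, put
\[ \Phi(d):=\Phi\bigl(e(P_1)-_F[d_1]x,\ \dots,\ e(P_r)-_F[d_r]x\bigr)\in E^0(X)[[x]], \]
and regard it as an element of $\A_+$. In this notation, $\delta=[-1]x$. The next result takes the place of the divisor equation.

\medskip

{\bf Theorem 3.} {\em Let $\sum_df_dQ^d\in\L_\theta$, and let $\Phi_\a$ be finitely many series as above. For all small scalars $\epsilon_\a$ and all small scalar-valued $\lambda_\a\in\A_+$, the collection
\[ \sum_df_dQ^d\Bigl(1+\sum_\a\lambda_\a\Phi_\a(d)\Bigr)\exp\Bigl\{\frac1{[-1]x}\sum_\a\epsilon_\a\Phi_\a(d)\Bigr\} \]
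lies in $\L_\theta$. If the classes $\ch\Phi_\a(0)$ form a basis of $H$, then every point of $\L_\theta$ has this form.}

\medskip

{\tt Example.} Let $X$ be a threefold with $c_1=0$, and let $n_\b$ be its genus-0 Gopakumar--Vafa invariants. Suppose that $p$ is odd and $[-1]x=-x$, as happens for $p$-typical orientations. Let $D$ be the invariant derivation of $F$, normalized by $(Dx)(0)=1$. For $\a\in E^0(X)$ write $\ch\a=\a_0+\a_1+\cdots$ with $\a_k\in H^{2k}$. We show in Section 5 that
\begin{equation}\label{CY}
\lan\a\varphi\ran^E_{0,1,d}=\sum_{k\b=d}\frac{n_\b}{k^3}\sum_{k\z=0}\Bigl(\a_1(d)\,D(x\varphi)-\a_0\,D^2(x\varphi)\Bigr)\Big|_{x=x_\z}.
\end{equation}
So the Aspinwall--Morrison factor $k^{-3}$ is multiplied by a trace over the $k$-torsion of the formal group. For $\a=1$ and $\varphi=x$, the coefficient of $n_\b$ is $-2$ times the unpointed multiple cover contribution found by Yan \cite{Y} through torus localization. This is the factor predicted by the dilaton equation.

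\medskip

{\tt Remark 1.} For complex K-theory with its standard orientation, the problem was solved by Givental and Tonita \cite{GT} in genus 0, and by Givental \cite{GiIX} in all genera. For a general formal group, Coates and Givental \cite{CG,Co} computed the ``fake'' invariants, which retain in (\ref{char}) only the trivial action of $\Lambda$. The true invariants were constructed in \cite{AMS}, and an algebraic framework for them was proposed by Bouaziz, Huq-Kuruvilla and Lee \cite{BHL}. The closest computations known to us are Yan's \cite{Y}. They concern unpointed genus-0 invariants of local $\CC P^1$ (a problem also studied by T.~Large) and of Calabi--Yau threefolds. Other targets, toric ones in particular, are proposed there for further work.

We use Yan's Riemann--Roch formula, the theorem of Coates and Givental, and the decomposition of symmetric curves into stems, legs and tails from \cite{GT}. Two ingredients are new. Induced Euler systems replace the Adams operations, so that the orientation need not be compatible with power operations. The Lemma of Section 3 replaces the orbifold quantum Riemann--Roch theorems used in \cite{GT}. Theorem 3 is the analogue of Givental's reconstruction formulas \cite{GiE}, and is deduced from the cohomological one, for which see also \cite{CFK,Ir}.

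\medskip

{\tt Remark 2.} In \cite{AMS} the integration is applied to charts built from the Cauchy--Riemann equation. We do not prove that those are equivalent to the algebraic charts, and make no claim about non-projective symplectic targets.

\section{Proof of Theorem 1}

{\tt Step 1.} We describe the chart. The stack $M=X_{g,n,d}$ is a quotient stack with a projective coarse space. By \cite{Kr}, it embeds into a smooth proper Deligne--Mumford stack $Y$ with the same two properties. Let $I$ be its ideal.

Suppose first that the obstruction theory has the form $[V^*\to\Omega_Y|_M]$, where $V^*\to I/I^2$ is a surjection from a vector bundle. Extend $V$ as a smooth complex bundle to a neighborhood $U$ of $M$. Locally, $V$ has holomorphic extensions, and the surjection lifts to holomorphic sections $s_k$ of them which cut out $M$. Identify these extensions with $V$ by isomorphisms equal to the identity on $M$, and glue the $s_k$ by a partition of unity. The resulting section satisfies $s=s_k+o(|s_k|)$ near $M$. After shrinking $U$, its zero locus is therefore $M$. The triple $(U,V,s)$ is our chart. Following \cite{AMS}, the virtual integral of a class $a$ is
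\[ \int^E_Ya\cdot s^*(\text{Thom class of }V). \]
Here $a$ is extended to a neighborhood of $M$, and $\int^E_Y$ comes from the $K(h)$-local Poincar\'e duality for orbifolds.

In rational cohomology, the same construction gives $[M]^{vir}$. Indeed, consider the deformation of $Y$ to the normal cone $C_{M/Y}\subset V$, with parameter $\epsilon$. The section $s/\epsilon$ extends continuously to $\epsilon=0$, where it becomes the tautological section, and near $M\times\CC$ it vanishes exactly on $M\times\CC$.

In general, the obstruction theory takes the required form after pull-back to an affine bundle $Y'\to Y$ which comes from the coarse space of $Y$ and has an affine coarse space (Jouanolou's device). This is because vector bundles on the preimage of $M$ are projective objects, so that the map from $\Omega_Y$ to the cotangent complex lifts to the obstruction theory. We construct $V$ and $s$ on $Y'$, and restrict them to a $C^\infty$ section of $Y'\to Y$. In either case $T^{vir}=T_Y-V$.

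\medskip

{\tt Step 2.} The character map of \cite{HKR} is a natural ring homomorphism $\ch:E^*(Y)\to H^*(IY,R)$. It takes the Euler class of a line bundle with character $\chi$ and Chern class $y$ to $\theta_\chi(y)$. The Riemann--Roch formula \cite[Section 5]{Y} states that for a closed almost complex orbifold
\[ \int_Y^Ea=\int_{IY}\ch(a)\,\Td_\theta(T_Y). \]
By the splitting principle, the character of the Thom class of $V$ is the rational Thom class of the invariant part $V_0$, divided by $\Td_\theta(V)$. In local coordinates, passing to $IY$ means taking fixed loci. Therefore $(IU,V_0,s)$ is a chart as in Step 1 for $IM$, with the invariant part of the obstruction theory. This proves (\ref{char}). Since $E_0\subset R$, it also shows that the invariants do not depend on the choices made.

\medskip

{\tt Step 3.} Consider a stable map with an action of $\Lambda$. No element interchanges the branches of a node: either $p$ is odd, or the dual graph is a rooted tree. Call a node {\em rigid} if its stabilizer acts non-trivially on the smoothing line. Rigid nodes persist in equivariant deformations. Cutting them, we decompose the curve into {\em pieces}. Up to finite \'etale covers, each component of $IM$ is a component of a fiber product, over copies of $X$, of moduli stacks of pieces, with one factor for each $\Lambda$-orbit of pieces.

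The obstruction theory of $IM$, relative to the smooth stack of prestable curves with an action, is $R\Gamma(C,f^*T_X)^\Lambda$. It is the usual one for the map from the quotient curve. Thus the virtual class is the product of those of the pieces, restricted to the diagonals. Furthermore,
\begin{equation}\label{split}
T^{vir}=\sum_{\text{pieces}}T^{vir}_{\text{piece}}+\sum_{\text{rigid nodes}}\bigl(L_+^{-1}L_-^{-1}-T_X\bigr),
\end{equation}
where $L_\pm$ are the cotangent lines to the branches. An orbit of summands with stabilizer $\Gamma$ is an induced bundle, and by the definition of $\theta^\Gamma$,
\begin{equation}\label{ind}
\Td_\theta(\operatorname{Ind}_\Gamma^\Lambda V)=\Td_{\theta^\Gamma}(V).
\end{equation}

An element acting trivially on one component of a piece acts trivially on the tangent lines to the adjacent components at the nodes, and hence on the whole piece. So a piece is an admissible $G$-cover of its quotient, for a finite abelian group $G$. Mark all the ramification points. The stack of prestable admissible covers is smooth, and is flat, proper and quasi-finite over the stack of quotient curves \cite{ACV}. The virtual class of the stack of pieces is thus the flat pull-back of that of some $X_{g',n',d'}$ with $g'\leq g$.

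Marking a ramification point adds its tangent line to $T^{vir}_{\text{piece}}$. We should check that it does not affect stability. The stabilizer of a rational component acts on it by rotations, since it has odd order or fixes the point leading to the root. Suppose that the action is non-trivial, and that the component has at most two special points. Then both are fixed, since the order is odd or one of them is fixed already. So marking the two fixed points does not make the component stable.

\medskip

{\tt Step 4.} Let $\pi$ be the universal family of pieces, with the ramification points marked. Put $W=f^*T_X-\omega_{\log}^{-1}$. Comparing the tangent bundle of the stack of curves with the logarithmic one, we have
\begin{equation}\label{log}
T^{vir}_{\text{piece}}=R\pi_*W+\sum_{\text{nodes}}\O_B(B),
\end{equation}
where $B$ is the boundary divisor along which the node persists. At the marked points and the nodes, $\ch W$ equals $w:=\ch T_X-1$.

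The fixed locus of $\sigma\in G\setminus1$ consists of marked points and nodes. The Lefschetz--Riemann--Roch formula gives
\begin{multline}\label{lef}
\tr_\sigma\ch R\pi_*W=\sum_{\text{fixed marked points}}\frac{w}{1-\xi e^{\psi}}\\
+\iota_*\left[\frac{w}{-\psi_+-\psi_-}\left(\frac1{1-\xi^{-1}e^{\psi_+}}+\frac1{1-\xi e^{\psi_-}}-1\right)\right].
\end{multline}
Here $\iota$ is the map from the locus of fixed nodes, and in each fraction $\xi^{\pm1}$ is the eigenvalue of $\sigma$ on the corresponding cotangent line. The nodal term uses the identity $\frac{1-ab}{(1-a)(1-b)}=\frac1{1-a}+\frac1{1-b}-1$. Formula (\ref{lef}) is the Fourier transform over $G$ of the Grothendieck--Riemann--Roch formulas for twisted curves \cite{Ch,Ts}, and like them it is used after capping with the virtual class. For $\sigma=1$ the trace is given by Mumford's formula, which also involves the $\kappa$-classes $\pi_*\bigl(c_1(\omega_{\log})^kf^*\ch_lT_X\bigr)$.

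\medskip

{\tt Step 5.} The traces determine the Chern characters of the isotypic components. By (\ref{split})--(\ref{lef}), the integral (\ref{char}) is therefore a finite sum of products of integrals over stacks of pieces. Each integrand is a polynomial in $\psi$-classes, $\kappa$-classes, evaluation classes, and boundary push-forwards of such classes.

By the excess intersection formula, such a polynomial is a combination of boundary strata decorated with $\psi$-, $\kappa$- and evaluation classes. The decorations come from the quotient curves. Each stratum of the stack of admissible covers maps to a stratum of quotient curves with a degree independent of $X$. So we obtain a universal combination of decorated strata of $X_{g',n',d'}$. The splitting axiom reduces their integrals to those over the vertices, and $\kappa$-classes are eliminated by adding marked points, as in \cite{FP}. What remains is a polynomial in descendant invariants of the form stated. \qed

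\section{Proof of Theorem 2}

Write $\J^\z=\J_\theta^\z(t)$. In (\ref{J}), only the terms with $\chi_0=-\z$ have a pole. Let $u^\z(z)$ be the sum of $t^\z(z)$ and of the terms with $\chi_0\neq-\z$. It is a small power series. By (\ref{split}), it accounts for everything which can occur at a $\Lambda$-fixed special point of a piece whose cotangent line has character $\z$ and Chern class $z$: either a marked point, or a rigid node together with the whole branch behind it.

\medskip

{\tt Step 1.} Let $\J^{fake}_\theta$ be defined by (\ref{J}) with $\z=0$, retaining only the trivial action of $\Lambda$. The theorem of Coates and Givental (\cite{CG,Co}, see also \cite{GiF} and \cite[Section 5]{GT}) says the following.

{\em The range of $\J_\theta^{fake}$ consists of the series which are congruent to $\theta_0(-z)$ modulo $\m$ and lie in $z\Delta_0\Psi_0T_\tau$ for some $\tau$. This $\tau$ is unique, and the tangent space to the range at such a point is $\Delta_0\Psi_0T_\tau$.}

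It is stated there for $\kappa=1$. A constant factor $\kappa$ in $c_0$ multiplies the integrands by $\kappa^{\dim X-2+n+c_1(d)}$. It is absorbed by rescaling the input, the J-function, and Novikov's variables, which accounts for $\Psi_0$.

If $\chi_0=0$, then $\Lambda$ acts trivially on the piece containing the marked point $0$. Summing over all that is attached to this piece, we get
\begin{equation}\label{head}
\J^0=\J_\theta^{fake}(u^0).
\end{equation}
This proves (i).

\medskip

{\tt Step 2.} Let $\z$ have order $m>1$ and kernel $\Gamma$, and let $\chi_0=-\z$. The piece containing the marked point $0$ is called the {\em stem}. The group $\Gamma$ acts on it trivially. The cyclic group $\Lambda/\Gamma$ rotates a chain of components leading from $0$ to another smooth fixed point of the stem, denoted $\infty$, and permutes the other components freely. The cotangent line at $\infty$ has character $\z$.

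The point $\infty$ may be a marked point, a rigid node, or neither. In the last case, we mark it and compensate for its tangent line by the factor $\theta_{-\z}(-z)$. So the total input at $\infty$ is
\[ b(z):=\theta_{-\z}(-z)+u^\z(z). \]
The other special points of the stem form free orbits of rigid nodes. The branches attached to them, the {\em legs}, carry no marked points, since those are fixed by $\Lambda$. An orbit of legs is induced from one stable map with an action of $\Gamma$ which is non-trivial on the cotangent line at the node. By (\ref{ind}), the input at such an orbit is the series $u^0$ of the system $\theta^\Gamma$ at $t=0$, with $Q^d$ replaced by $Q^{md}$. Call it $u$.

The quotient of a stem with $n$ orbits of legs is a point of $X_{0,2+n,d}$. From now on $\psi$-classes refer to the quotient, so those of the stem at the fixed points are $\psi/m$. Ordering the orbits and choosing a point in each is a cover of degree $n!\,m^n$. Stems with these choices have degree $m^n/m$ over $X_{0,2+n,d}$, since the cyclic cover branched at $0$ and $\infty$ is unique and has $m$ automorphisms. Therefore
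\begin{multline}\label{stem}
\J^\z=b(z)+\sum_{n,d}\frac{Q^{md}}{m\,n!\,\Td_\theta(T_X)}\\
\times\ev_{0*}\left([X_{0,2+n,d}]^{vir}\,\frac{\Td_\theta(T^{vir}_{\text{stem}})\,b(\psi_\infty/m)\prod_iu(\psi_i)}{\theta_0(-z-\psi_0/m)}\right).
\end{multline}

\medskip

{\tt Step 3.} We compare $\Td_\theta(T^{vir}_{\text{stem}})$ with $\Td_{\theta^\Gamma}(\bar T)$, where $\bar T$ is the virtual tangent bundle of $X_{0,2+n,d}$. Let $T_j$, $0\leq j<m$, be the component of $T^{vir}_{\text{stem}}$ of character $-j\z$. Let $\iota$ now be the map from the disjoint union of the boundary divisors of $X_{0,2+n,d}$ which separate $0$ from $\infty$. Let $\psi_+$ refer to the branch on the side of $0$, and $\psi_-$ to the other one. Put
\[ v=-\psi_+-\psi_-,\qquad g_a(\psi)=\frac{e^{a\psi}-1}{e^\psi-1}. \]
We claim that
\begin{equation}\label{diff}
\ch(T_j-\bar T)=\b_j(\psi_0)+\a_j(\psi_\infty)+\iota_*\frac{\a_j(\psi_+)+\b_j(\psi_-)+\gamma_j(v)}{v},
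\end{equation}
where $\a_0=\b_0=0$, $\gamma_0=e^{v/m}-e^v$, and for $j>0$
\[ \a_j=-w\,g_{1-j/m},\qquad\b_j=-w\,g_{j/m},\qquad\gamma_j=w+1-e^v. \]
The numerator is divisible by $v$, because $g_{1-a}(\psi)+g_a(-\psi)=1$.

Indeed, $W$ is pulled back from the quotient curve. So the invariant part of $R\pi_*W$ is the corresponding term of $\bar T$. To compare the other parts with it, substitute
\[ \frac1{1-\xi e^{\psi/m}}=\sum_{j=0}^{m-1}\xi^j\,\frac{e^{j\psi/m}}{1-e^\psi} \]
into (\ref{lef}), and subtract the coefficient of $\xi^0$ from that of $\xi^j$. A separating divisor pulls back to $m$ times the divisor of stems, and this cancels the factor $1/m$ in its normal class. For $j>0$ we obtain the right side of (\ref{diff}) with $w$ in place of $\gamma_j$.

It remains to compare the nodal terms of (\ref{log}). A free orbit of nodes contributes equally to each $T_j$ and to $\bar T$. A separating node contributes $\iota_*\frac{e^v-1}{v}$ to $\ch\bar T$, contributes $\iota_*\frac{e^{v/m}-1}v$ to $\ch T_0$, and contributes nothing to the other $T_j$. This proves (\ref{diff}).

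For a series $s=\sum s_ky^k/k!$ and an expression $\phi$ with homogeneous parts $\phi_k$ of complex degree $k$, write $s[\phi]=\sum s_k\phi_k$. Put
\[ A=\exp\sum_js_{-j\z}[\a_j],\qquad B=\Bigl(\prod_{j>0}c_{-j\z}(0)\Bigr)^{1-\dim X}\exp\sum_js_{-j\z}[\b_j]. \]
These are invertible elements of $H[[\psi]]$. The constant in $B$ accounts for the rank of $T_j-\bar T$, which is $1-\dim X$ for $j>0$. Formula (\ref{diff}) gives
\begin{equation}\label{ratio}
\Td_\theta(T^{vir}_{\text{stem}})=\Td_{\theta^\Gamma}(\bar T)\,B(\psi_0)\,A(\psi_\infty)\,e^{\iota_*N},
\end{equation}
where $N\in H[[\psi_+,\psi_-]]$ is defined by
\[ vN=\sum_js_{-j\z}\bigl[\a_j(\psi_+)+\b_j(\psi_-)+\gamma_j(v)\bigr]. \]
Introduce the power series
\[ P(\psi_+,\psi_-):=\frac{v}{\theta^\Gamma_0(v)\,\Td_{\theta^\Gamma}(T_X)}. \]
Since $\gamma_j=\ch T_X-e^v$ for $j>0$, exponentiating the definition of $N$ yields
\begin{equation}\label{prop}
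P\,e^{vN}=A(\psi_+)\,B(\psi_-)\,\frac{v/m}{\theta_0(v/m)\,\Td_\theta(T_X)}.
\end{equation}

\medskip

{\tt Step 4.} We now remove the factor $e^{\iota_*N}$. For $k,a\in H[[\psi]]$ and a parameter $\rho$, put
\begin{multline*}
\{k,a\}_\rho:=\sum_{n,d}\frac{Q^{md}}{n!}\ev_{0*}\Bigl([X_{0,2+n,d}]^{vir}\,\Td_{\theta^\Gamma}(\bar T)\,e^{\rho\,\iota_*N}\\
\times k(\psi_0)\,a(\psi_\infty)\prod_iu(\psi_i)\Bigr).
\end{multline*}
This expression is small, and is polynomial in $\rho$ modulo each power of $\m$. Put $P_\rho=Pe^{\rho vN}$, and define $V_\rho:H[[Z]]\to H((Z))$ by
\[ V_\rho a:=a(Z)+\left\{\frac{P_\rho(Z,\psi)}{-Z-\psi},\,a\right\}_\rho. \]

\medskip

{\bf Lemma.} {\em The operators $V_0$ and $V_1$ have the same range.}

\medskip

{\tt Proof.} On a separating divisor, $\bar T$ is the sum of the tangent bundles of the two sides and of $L_+^{-1}L_-^{-1}-T_X$. The class $\iota_*N$ restricts to the sum of the same classes on the two sides and of the self-intersection term $vN$. So $\Td_{\theta^\Gamma}(\bar T)e^{\rho\,\iota_*N}$ restricts to the product of the same classes on the two sides and of $P_\rho(\psi_+,\psi_-)$.

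Define a small operator on $H[[Z]]$ by $K_\rho a=\{(P_\rho N)(Z,\psi),a\}_\rho$, and differentiate $V_\rho a$ in $\rho$. The derivative of $P_\rho$ contributes $K_\rho a$. The derivative of $e^{\rho\,\iota_*N}$ inserts $\iota_*N$. By the splitting axiom and the factorization above, this amounts to replacing the input $a$ in the bracket with $K_\rho a$. Together,
\[ \frac{d}{d\rho}V_\rho=V_\rho K_\rho. \]
Hence $V_1=V_0U_1$, where $U_\rho$ is the solution of $dU/d\rho=UK_\rho$ with $U_0=1$. The operator $U_1$ is congruent to $1$ modulo $\m$, and so is invertible. \qed

\medskip

{\tt Step 5.} By (\ref{head}) for the system $\theta^\Gamma$, the operator $V_0$ is the differential of $\J^{fake}_{\theta^\Gamma}$ at the point $\J^0_{\theta^\Gamma}(0)$, with $Q^d$ replaced by $Q^{md}$. Put $Z=mz$. By Step 1, the range of $V_0$ is $\Delta^\Gamma_0(mz)\,\Psi_\z T_{\tau(\Gamma)}$, where $\Delta_0^\Gamma$ is the series $\Delta_0$ of the induced system.

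On the other hand, by (\ref{ratio}) and (\ref{prop}), formula (\ref{stem}) reads
\[ A(mz)\,\J^\z=V_1\bigl(A(Z)\,b(Z/m)\bigr). \]
By the Lemma, $\J^\z\in A(mz)^{-1}\Delta_0^\Gamma(mz)\,\Psi_\z T_{\tau(\Gamma)}$.

Let us compute the factor in front. The summand $-1$ of $w$ contributes an invertible scalar power series, which preserves the module and may be dropped. For a power series $g$ we have $s[e^yg(z)]=g(z\p_y)s(y)$. So the logarithm of the factor is the sum, over the Chern roots $y$ of $T_X$, of
\[ \sum_{j=1}^{m}\left(\frac{e^{-jz\p_y}-e^{-mz\p_y}}{1-e^{-mz\p_y}}+\frac{e^{-mz\p_y}}{1-e^{-mz\p_y}}\right)s_{-j\z}(y). \]
The first fraction comes from $A^{-1}$ and the second from $\Delta_0^\Gamma$. The sum is $\log\Delta_\z$. This proves (ii).

\medskip

{\tt Step 6.} Conversely, let $f$ satisfy (i) and (ii). Write its projection to $\A_+$ as $\delta+t$, and put $f'=\J_\theta(t)$. Then $f'$ satisfies the same conditions, and $f-f'\in\A_-$. Suppose that $f\equiv f'$ modulo $\m^k$, as is the case for $k=1$.

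By Step 1, $f^0$ and $f'^0$ are values of $\J_\theta^{fake}$. By Step 5, for $\z\neq0$ the series $f^\z$ and $f'^\z$ are values of $A^{-1}V_1$. For each of these maps, a change of the input by an element of $\m^k$ changes the value, modulo $\m^{k+1}$, by that element times an invertible power series. So the inputs agree modulo $\m^k$, and $f-f'$ has no poles modulo $\m^{k+1}$. Since $f-f'\in\A_-$, it vanishes modulo $\m^{k+1}$. By induction, $f=f'$. \qed

\section{Proof of Theorem 3}

Let $\D_i$ be the operator which multiplies the $Q^d$-term of a series by $\ell_i-d_iz$. We use the following consequences of the cohomological divisor equation \cite[Section 2]{GiE}. {\em The operators $\D_i$ preserve $T_\tau$ and $zT_\tau$, also when $\tau$ depends on $Q$. For a polynomial $\phi$ in $z$ and the $\D_i$, the flow $e^{\epsilon\phi/z}$ preserves the cone $\bigcup_\tau zT_\tau$.} The second statement follows from the first, which shows that the vector field $f\mapsto\phi f/z$ is tangent to the cone. Both extend to power series $\phi$, because the powers of $\ell_i-d_iz$ tend to zero $z$-adically and $T_\tau$ is closed.

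The $\z$-component of $\Phi(d)$ is
\[ \Phi\bigl(\theta_{-d_1\z}(\ell_1-d_1z),\dots,\theta_{-d_r\z}(\ell_r-d_rz)\bigr). \]
For $\z=0$, termwise multiplication by it is a power series in the $\D_i$. It commutes with $\Delta_0$, which does not depend on $Q$. Moreover $\Psi_0=1$, and $\delta^0$ is $z$ times an invertible scalar series. So the exponential factor preserves condition (i). The linear factor preserves each $zT_\tau$, and hence condition (i) too.

Let $\z\neq0$ have order $m$. The module $\Psi_\z T_{\tau(\Gamma)}$ is spanned by vectors $Q^e\Psi_\z a$ with $a\in T_{\tau(\Gamma)}$. We have
\[ \D_i\bigl(Q^e\Psi_\z a\bigr)=Q^e\bigl(\Psi_\z\D_ia-e_iz\Psi_\z a\bigr), \]
so the module is preserved by the $\D_i$. All degrees $d$ occurring in such a vector satisfy $d_i\z=e_i\z$. Hence $\Phi(d)$ acts on the vector as a power series in the $\D_i$, and preserves the module. Since $\delta^\z$ is invertible, both factors preserve condition (ii).

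By Theorem 2, the collection in question lies in $\L_\theta$ when the $\epsilon_\a$ are independent parameters. They can then be specialized to any small values.

Finally, project the collection to $\A_+$, and write the result as $\delta+t$. Modulo $\m$, the linear part of the map $(\epsilon,\lambda)\mapsto t$ is
\[ \sum_\a(\epsilon_\a+\delta\lambda_\a)\,\ch\Phi_\a(0). \]
Every scalar element of $\A_+$ is uniquely of the form $\epsilon+\delta\lambda$, because the only zero of $\delta$ is a simple one at $\z=0$. So the linear part is bijective when the classes $\ch\Phi_\a(0)$ form a basis. Successive approximation in powers of $\m$ then produces any prescribed $t$. \qed

\section{Further implications and generalizations}

{\bf A. Morava K-theory.} Let $p$ be odd, and let $K$ be the 2-periodic Morava $K$-theory obtained by reducing $E$ modulo the maximal ideal of $E_0$, with the induced orientation. The map $E\to K$ respects Thom classes and Poincar\'e duality, and hence the virtual integrals. If $H^*(X,\ZZ)$ has no $p$-torsion, the Atiyah--Hirzebruch spectral sequences degenerate, and $E^*(X)\to K^*(X)$ is onto. Then all descendant invariants in $K$-theory are reductions of those in $E$-theory. By Theorem 1 they are determined, in all genera, by the rational invariants. For general $X$ the same holds for insertions which lift to $E^*(X)$. Thus new information can come only from the classes which do not lift. Compare the use of torsion classes in the introduction of \cite{AMS}.

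\medskip

{\bf B. Toric manifolds.} When $H^*(X,\QQ)$ is generated in degree 2, the spaces $T_\tau$ are reconstructed in \cite{GiE} from one point of the cohomological cone. For a projective toric manifold such a point is supplied by the mirror theorem \cite{Ir}. Theorem 2 then computes $\J_\theta(0)$ recursively, and Theorem 3 produces the whole of $\L_\theta$ from it. This gives an algorithm for the non-equivariant pointed genus-0 invariants of the projective toric targets proposed in \cite{Y}.

\medskip

{\bf C. Calabi--Yau threefolds.} We derive (\ref{CY}). Since $p$ is odd, the identity $\theta_{-\z}(-z)=-\theta_\z(z)$ passes to all induced systems. Let $N_d=\sum_{k\b=d}n_\b/k^3$ be the rational invariants, $[d]\in H^4$ the class dual to $d$, and
\[ G(z)=\sum_{d\neq0}N_dQ^d\left(\frac{[d]}{z^2}+\frac{2[pt]}{z^3}\right). \]
Products of classes from $H^{\geq4}$ vanish. So do invariants of non-zero degree with such an insertion, because their virtual classes are pulled back from 0-cycles on $X_{0,0,d}$. For $\nu\in H^{\geq4}$, the divisor and dilaton equations therefore give $\J^H(\nu)=-z(1-\nu/z+G)$. In particular, $T_\nu$ contains $1-\nu/z+G$ and $H^{\geq4}[[z]]$.

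Let $f\in\delta+\A_-$ be the collection whose principal parts are those of $\delta^\z\Psi_\z G$. Then $f^\z/\delta^\z-1-\Psi_\z G$ takes values in $H^{\geq4}$. It has no pole for $\z\neq0$, and at most a simple pole for $\z=0$. Every $a\in\A_-$ satisfies
\[ \sum_\z\Res_{z=0}\frac{a^\z(z)\,dz}{\theta_\z(z)}=0, \]
since for the generating collections of $\A_-$ the two residues are $\pm\kappa/\theta_{-\chi}(-\psi)$. Apply this to $a=f-\delta$. As $\theta_\z(z)=-\delta^\z$ and $G$ has no residue, the simple pole is absent.

Let $\nu(\theta)\in H^{\geq4}$ be the residue of $\log\Delta_0$. Since $c_1=0$, the series $\Delta_\z^{-1}$ equals, up to an invertible scalar series, $1-\nu(\theta^\Gamma)/mz$ modulo $H^{\geq4}[[z]]$. Hence $f$ satisfies (i) with $\tau=\nu(\theta)$, and satisfies (ii) with $\nu(\theta^\Gamma)$ in place of $\tau(\Gamma)$. This holds for all induced systems at once. By Theorem 2 and induction on the degree, $\tau(\Gamma)=\nu(\theta^\Gamma)$ and $f=\J_\theta(0)$.

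Substitute this into (\ref{res}), and change the signs of $z$ and $\z$. Writing $m$ for the order of $\z$, we get
\[ \lan a\ran^E_{0,1,d}=\sum_{\z:\ m|d}\frac{N_{d/m}}{m^3}\,\Res_{z=0}\int_X\theta_\z(z)\,a^\z(z)\left(\frac{[d]}{z^2}-\frac{2[pt]}{z^3}\right)dz. \]
The derivative in $z$ acts on functions of $x=\theta_\z(z)$ as $D$. Also $N_{d/m}/m^3$ is the sum of $n_\b/k^3$ over all decompositions $k\b=d$ with $m|k$. Formula (\ref{CY}) follows.

\medskip

{\bf D. Other groups.} The proof of Theorem 2 applies without change to Euler systems on $\Lambda=\widehat\ZZ^{\,h}$ over any $\QQ$-algebra. For $h=1$ and $\theta_\chi(y)=1-\chi(1)^{-1}e^{-y}$, formula (\ref{char}) is Kawasaki's formula, and Theorem 2 becomes a form of the adelic characterization of quantum K-theory \cite{GT}.

\end{document}
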